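# Graphs of nonnegative Bakry–Émery curvature grow like products of cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the volume growth of graphs of maximum degree at most $D$ that satisfy $CD(0,\infty)$. Up to a factor depending only on $D$, at every centre and every radius, balls have the same size as in one fixed Cartesian product of $\lfloor D/2\rfloor$ cycles and lines. In particular, the growth exponent exists and is an integer. Previously, volume doubling and the upper bound $Cr^{\lfloor D/2\rfloor}$ were known. We also show that every harmonic function of linear growth has constant gradient norm.

## 1. Introduction

Fix $D\ge2$ and put $N=\lfloor D/2\rfloor$. On a simple graph $G=(V,E)$ let
$$\Delta f(x)=\sum_{y\sim x}(f(y)-f(x)),\qquad 2\Gamma(f,g)=\Delta(fg)-f\Delta g-g\Delta f,$$
$$2\Gamma_2(f,g)=\Delta\Gamma(f,g)-\Gamma(f,\Delta g)-\Gamma(g,\Delta f).$$
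Call $G$ *admissible* if it is connected, has degrees at most $D$, and satisfies $CD(0,\infty)$, that is, $\Gamma_2(f):=\Gamma_2(f,f)\ge0$ for all $f$. Let $B(x,r)$ be the closed ball for the graph distance $d$, and let $v(x,r)=|B(x,r)|$. The positive constants $c,C$, and those implicit in $\asymp$, depend only on $D$.

### Previous results

Cushing, Liu and Peyerimhoff [CLP] developed the local theory of this curvature and computed it for Cartesian products. As an analogue of Bishop's theorem, they conjectured that admissible graphs have polynomial growth.

Salez [Sa] proved their weaker conjecture that admissible graphs cannot form expanders. Münch [Mü] and Pajot–Russ [PR] proved volume doubling under $CD(0,n)$ with $n<\infty$. Blachar–Pajot–Salez [BPS] proved it for edge-regular admissible graphs. The best general results I know of are the following.

* **Guo–Huang–Huang [GHH].** Admissible graphs satisfy volume doubling and a scale-invariant Poincaré inequality. This proves the conjecture.
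* **Ding–Liu–Zhou [DLZ].** Admissible graphs, and certain weighted graphs, satisfy $v(x,r)\le Cr^N$ for $r\ge1$. The exponent is optimal.

These results do not exclude growth like $r^{3/2}$ or $r\log r$, or an oscillating exponent. Nor do they compare balls with distant centres uniformly.

### New results

**Theorem 1.** *For every admissible graph there are $\infty\ge L_1\ge\dots\ge L_N\ge1$ such that*
$$v(x,r)\asymp\prod_{i=1}^N\min(r,L_i)\qquad\text{for all }x\in V,\ r\ge1 .$$

Every tuple $(L_i)$ occurs. Take the Cartesian product of cycles of lengths $\lceil L_i\rceil+2$, with a factor $\mathbb Z$ when $L_i=\infty$. It is admissible by the product theorem in [CLP]. So Theorem 1 is a complete classification up to constants.

**Corollary 2.** *Let $G$ be admissible. There is an integer $k\in\{0,\dots,N\}$ such that, for all $x,y\in V$ and $1\le r\le R$:*

1. *$cr^k\le v(x,r)\le C_G\,r^k$, where $C_G$ depends only on $G$;*
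2. *$c(R/r)^k\le v(x,R)/v(y,r)\le C(R/r)^N$.*

*Moreover, if $v(x,R)\le c(R/r)^{j+1}v(x,r)$ for one choice of $x,r,R$ and an integer $0\le j<N$, then $v(y,R'')\le C(R''/R')^jv(y,R')$ for all $y$ and all $R''\ge R'\ge R$.*

Indeed, $k$ is the number of infinite $L_i$, and the last hypothesis forces $L_{j+1}<R$.

**Theorem 3.** *On an admissible graph, every harmonic function $h$ of at most linear growth has constant $\Gamma(h)$. If these functions form a space of dimension $l+1$, then there are a harmonic surjection $a:V\to\mathbb Z^l$ and integers $w_s=w_{-s}\ge0$, for $s\in\mathbb Z^l\setminus\{0\}$, such that every vertex $x$ has exactly $w_s$ neighbours $y$ with $a(y)=a(x)+s$.*

Integrality is a discrete phenomenon: a paraboloid has positive curvature and area growth $r^{3/2}$. Piecewise monomial growth is known for vertex-transitive graphs of polynomial growth (see Tessera–Tointon [TT]), but here no symmetry is assumed. Our constants come from compactness and are not explicit.

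### Method

Harmonic functions with constant gradient norm split the adjacency matrix into commuting pieces (§3). Every harmonic 1-form is uniformly close to an exactly parallel one on a ball of proportional radius (§4). This gives exact lattice charts, with a locally constant number of vertices per unit volume, on the regular part of any scaling limit (§5). The regular part is connected (§6). Hence this density can be carried across arbitrarily many scales and locations without accumulating error (§7).

The use of harmonic functions, scaling limits and connected regular sets is modelled on Cheeger–Colding theory [CC], though no result of that theory is used. We also use a commutator argument of Kleinecke–Shirokov type and a rearrangement of Steinitz type. The dimension bound $N$ in §3 is a local version of a bound in [DLZ].

## 2. Analytic tools

All graphs are now admissible. A *form* is an antisymmetric function $\alpha$ on oriented edges, also regarded as a matrix. Put
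$$\nabla f(x,y)=f(y)-f(x),\quad \operatorname{div}\alpha(x)=\sum_y\alpha(x,y),\quad \langle\alpha,\beta\rangle(x)=\tfrac12\sum_y\alpha(x,y)\beta(x,y).$$
Thus $|\nabla f|^2=\Gamma(f)$. We use $\operatorname{div}$ and $|\cdot|$ also for antisymmetric kernels supported on pairs at distance at most $2$. The average over $B$ is written $\operatorname{Av}_B$.

We use the following known results. By [GHH], for $r\ge1$ and $B=B(x,r)$,
$$v(x,2r)\le Cv(x,r),\qquad \sum_{B}|f-\operatorname{Av}_Bf|^2\le Cr^2\sum_{B(x,3r)}|\nabla f|^2 .$$
By [HK, Theorem 5.1], these imply, for some $\nu=\nu(D)>2$,
$$\big(\operatorname{Av}_{B}|f-\operatorname{Av}_Bf|^\nu\big)^{1/\nu}\le Cr\big(\operatorname{Av}_{B(x,32r)}|\nabla f|^2\big)^{1/2}.\tag{2.1}$$
By [De], they also imply the Harnack inequality and two-sided Gaussian bounds for the walk $I+\Delta/(2D)$. In particular, nonnegative harmonic functions are constant.

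Let $p_t$ be the kernel of $P_t=e^{t\Delta}$, and let $\tau=\max(1,\sqrt t)$. Then
$$p_t(x,y)+\tau|\nabla p_t(x,\cdot)|(y)\le \frac{C\,e^{-c\,d(x,y)/\tau}}{v(x,\tau)}\qquad(t\ge0),\tag{2.2}$$
$$p_t(x,y)\ge \frac{c}{v(x,\sqrt t)}\qquad(t\ge1,\ d(x,y)\le5\sqrt t).\tag{2.3}$$
The bounds on $p_t$ follow by averaging the Gaussian bounds over a Poisson number of steps. The gradient bound follows by applying the inequality $2t\,\Gamma(P_tf)\le P_t(f^2)$ of [LL] to $f=p_t(x,\cdot)$.

**Lemma 2.1.** *Let $r\ge1$.*

*(a) There is a cutoff $\chi:V\to[0,1]$ for $B(x,r)$: it equals $1$ on $B(x,r/2)$, vanishes outside $B(x,3r/4)$, and satisfies $r|\nabla\chi|+r^2|\Delta\chi|\le C$.*

*(b) $|\nabla f|(x)\le C\big(r^{-1}\sup_{B(x,r)}|f|+r\sup_{B(x,r)}|\Delta f|\big)$.*

*(c) If $B(x,3r)\ne V$, the mean exit time from $B(x,r)$ is at most $Cr^2$, from any starting point.*

*Proof.* In (a) and (b) we may assume $r$ is large.

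(a) Let $u=P_t\,d(x,\cdot)$ with $t=cr^2$. By (2.2) and summation by parts, $|u-d(x,\cdot)|\le C\sqrt t$, $|\nabla u|\le C$ and $|\Delta u|\le C/\sqrt t$. For small $c$, a fixed smooth function of $u/r$ works.

(b) Let $\chi$ be a cutoff for $B(x,r/2)$, and take the gradient at $x$ of
$$\chi f=P_{r^2}(\chi f)-\int_0^{r^2}P_t\big(\chi\Delta f+f\Delta\chi+2\Gamma(\chi,f)\big)\,dt .$$
The bound $\|\nabla P_tg\|_\infty\le t^{-1/2}\|g\|_\infty$ handles all terms but the last. The function $\Gamma(\chi,f)$ is supported at distance $\asymp r$ from $x$, so by (2.2) it contributes at most $C\operatorname{Av}_{B(x,r/2)}|\nabla f|$. To bound this, sum $2|\nabla f|^2=\Delta(f^2)-2f\Delta f$ against a cutoff for $B(x,r)$.

(c) Some ball of radius $r/2$ is disjoint from $B(x,r)$ and lies within distance $5r$ of all its points. By (2.3), the walk is in that ball at time $r^2$ with probability at least $c$. Iterate. ∎

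**Lemma 2.2.** *Let $B_i=B(x,2^i)$ and $J\ge4$. Suppose $u,e\ge0$ and $\Delta u=e+\operatorname{div}Y$ on $B_J$, where $Y$ is antisymmetric of range $2$. Then for $0\le j<J$,*
$$\operatorname{Av}_{B_j}u+\sum_{i=j}^{J-1}4^i\operatorname{Av}_{B_i}e\le C\operatorname{Av}_{B_J}u+C\sum_{i=j}^J2^i\operatorname{Av}_{B_i}|Y| .$$

*Proof.* Let $\chi$ be a cutoff for $B_J$ and put $\Psi=\chi\int_{4^j}^{4^J}p_t(x,\cdot)\,dt$. Split the integral at the times $4^i$, and write $\pi_i=1_{B_i}/|B_i|$. Then (2.2), (2.3) and doubling give
$$\Psi\ge c\sum_{i=j}^{J-1}4^i\pi_i,\qquad \Delta\Psi\le C\pi_J-c\pi_j,\qquad \max_{d(y,z)\le2}|\Psi(z)-\Psi(y)|\le C\sum_{i=j}^J2^i\pi_i(y).$$
Here, at a point of $B_l\setminus B_{l-1}$, the exponential tails from the scales $i<l$ are absorbed in the term $i=l$. Multiply the equation by $\Psi$ and sum by parts. ∎

## 3. Parallel forms

Call $a$ *affine* on a set if $\Delta a=\Gamma_2(a)=0$ there. Since $\Gamma_2$ is positive semidefinite at each vertex, this is a linear condition.

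The values of a form $\omega$ are its *labels*. For $s\ne0$, let $A_s$ be the adjacency matrix of the oriented edges with label $s$. Define $A_0$ by
$$\sum_sA_s=\Delta+(D+1)I .$$
Then $A_0$ has nonnegative entries, which are positive exactly on the diagonal and on the edges with label $0$.

Let $\mu_x(\omega)\in\mathbb R^D$ list the labels of the edges leaving $x$, padded with zeros and sorted. On these lists use the norm $|\mu|^2=\frac12\sum\mu_i^2$. Sorting is $1$-Lipschitz.

**Lemma 3.1.** *There is an integer $K=K(D)\ge4$ such that, if $a$ is affine on $B(x,K)$, the form $\nabla a$ has these properties:*

1. *$\mu_y=\mu_x$ for all $y\sim x$;*
2. *row $x$ of $[A_s,A_t]$ vanishes for all $s,t$;*
3. *$s$ and $-s$ have the same multiplicity in $\mu_x$.*

*Moreover, for every $f$ and $x$ there is a function $a$, affine on $B(x,K)$, with $|f-a|\le CH_f(x)$ on $B(x,K+2)$, where*
$$H_f(x)^2=\sum_{B(x,K)}\big(\Gamma_2(f)+(\Delta f)^2\big).$$

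*Proof.* First let $a$ be affine on all of $V$. Then $\Gamma(a)$ is nonnegative and harmonic, hence constant. Consider the derivation $(\partial M)(x,y)=M(x,y)(a(y)-a(x))$ on finite-range matrices. Each $M_j=\partial^j\Delta$ is bounded on $\ell^2(V)$.

We claim that every $M_j$ commutes with $\Delta$. We have $M_1g=2\Gamma(a,g)$, and semidefiniteness gives $\Gamma_2(a,g)=0$ for all $g$. Hence $[\Delta,M_1]=0$. If $[\Delta,M_j]=0$, applying $\partial$ gives
$$Z:=[\Delta,M_{j+1}]=-[M_1,M_j].$$
So $Z$ commutes with $\Delta$, and $e^{it\Delta}M_{j+1}e^{-it\Delta}=M_{j+1}+itZ$. The left side is bounded in $t\in\mathbb R$, so $Z=0$. This proves the claim.

It follows that
$$M(\theta)=\sum_j\frac{(i\theta)^j}{j!}M_j=e^{-i\theta a}\Delta e^{i\theta a}=\sum_se^{i\theta s}A_s-(D+1)I$$
commutes with $M(0)$. Conjugating by $e^{i\theta' a}$ shows that all the $M(\theta)$ commute with each other. Each entry of $[M(\theta),M(\theta')]$ is a finite exponential sum, and comparing coefficients gives (2). Next, $A_s\mathbf 1$ is nonnegative and harmonic, hence constant, which gives (1). The diagonal of $[A_s,A_{-s}]=0$ gives (3).

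Now suppose that no $K$ works. Take counterexamples with $K\to\infty$, and pass to a local limit $(G,x)$ of the rooted graphs. It is admissible. In $G$, the functions on $B(x,r+2)$ that are affine on $B(x,r)$ form an inverse system of finite-dimensional spaces. In such a system the images at each level stabilise, and the stable images surject onto one another. So for some $r$, every function affine on $B(x,r)$ agrees on $B(x,2)$ with a globally affine function. Properties (1)–(3) depend only on the values on $B(x,2)$, and the counterexamples eventually have the same $(r+3)$-ball as $G$. This is a contradiction.

Finally, $H_f(x)^2$ is a semidefinite quadratic form in $f|_{B(x,K+2)}$, and its kernel consists of the affine functions. Only finitely many such forms occur, so their nonzero eigenvalues are at least $c$. ∎

A form is *harmonic* (respectively *parallel*) *at $x$* if, on the edges of $B(x,K+2)$, it is the gradient of a function that is harmonic (respectively affine) on $B(x,K)$. It is harmonic or parallel on a set if it is so at each point.

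Let $B$ be a ball, and identify forms that agree on all edges meeting $B$. By Lemma 3.1(1) and polarisation, $\langle\omega,\omega'\rangle$ is constant on $B$ for parallel forms $\omega,\omega'$. So these forms make up a Euclidean space, and restriction to a smaller ball is isometric.

An orthonormal tuple $\omega=(\omega^1,\dots,\omega^p)$ of parallel forms has labels in $\mathbb R^p$. Applying Lemma 3.1 to a generic linear combination shows that (1)–(3) hold for these vector labels. If $w_s=w_{-s}$ are their multiplicities, orthonormality says
$$\sum_{\text{pairs }\pm s}w_s\,s\otimes s=I_p .$$
There are at most $N$ pairs. Hence $p\le N$, the labels span $\mathbb R^p$, and $|s|\le1$.

Walks are allowed to pause, and a pause has label $0$. Write $|\gamma|$ for the length of a walk and $\omega(\gamma)$ for the sum of its labels.

**Lemma 3.2 (shuffling).** *Let $\omega$ be an orthonormal tuple of parallel forms on $B(x,\ell)$, and let $\gamma$ be a walk of length $\ell$ from $x$. There is a walk with the same endpoints, length and label sum, all of whose subwalks $\sigma$ satisfy*
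$$\Big|\omega(\sigma)-\frac{|\sigma|}{\ell}\,\omega(\gamma)\Big|\le C .$$

*Proof.* The $A_s$ commute and have nonnegative entries. So two consecutive labels can be exchanged by changing only the vertex between them, and the labels can be put in any order. If $s$ occurs $n_s$ times, give its $i$-th copy the time $i/n_s$, and order by time. The first $j$ steps then contain $jn_s/\ell+O(D)$ copies of $s$. ∎

## 4. Harmonic forms are close to parallel forms

**Theorem 4.1.** *For every $\delta>0$ there is $\theta=\theta(D,\delta)\in(0,1)$ with the following property. If $R\ge1/\theta$ and $\alpha$ is harmonic with $|\alpha|\le1$ on $B(x,R)$, then there is a form $\omega$, parallel on $B(x,\theta R)$, with $|\alpha-\omega|\le\delta$ there.*

*Proof.* Using local primitives $h$ of $\alpha$, put $e=\Gamma_2(h)$ and $H=H_h$. All computations take place in $B(x,R/2)$, with $R$ large. We have
$$\Delta|\alpha|^2=2e,\qquad |\mu_y(\alpha)-\mu_z(\alpha)|\le CH(y)\quad(z\sim y),\tag{4.1}$$
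the second by Lemma 3.1. Fix a sorted vector $\mu$ with $|\mu|\le1$, and put $g(y)=|\mu_y(\alpha)-\mu|$. Then $|\nabla g|\le CH$.

*Step 1: rounding.* Choose an odd Lipschitz function $\psi$ that equals $s$ near each $s\in\{0,\pm\mu_1,\dots,\pm\mu_D\}$. Let $\omega=\psi\circ\alpha$. For a sufficiently small $\delta_\mu>0$ the following hold.

* If $g(y)\le\delta_\mu$, then $\mu_y(\omega)=\mu$ and $|\alpha-\omega|(y)=g(y)$.
* If $g\le\delta_\mu$ on $B(y,K+2)$, then $\omega$ is parallel at $y$.

The first is clear. For the second, consider the divergences of $\omega$ in that ball and its sums around closed walks there of length at most $2K+5$. They are $O(\delta_\mu)$, and they lie in a finite set determined by $\mu$ and $D$. So they vanish. Thus $\omega$ has a harmonic local primitive with constant gradient norm, and such a function is affine.

*Step 2: an equation for $g^2$.* Let $S=\{y:\max_{B(y,K+3)}g>\delta_\mu\}$. We claim that
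$$\Delta(g^2)=2e+\operatorname{div}Y,\qquad |Y|\le C_\mu H\,1_S,\tag{4.2}$$
for an antisymmetric kernel $Y$ of range $2$.

Put $F=2\langle\alpha,\omega\rangle$, $\beta=\operatorname{div}\omega$ and $M=[\Delta,\omega]$. The matrix $M$ is symmetric, and $M\mathbf 1=\Delta\beta$. Locally $F=\omega h-\beta h$, where $\omega$ acts as a matrix. Since $\Delta h=0$, we have $\Delta F=Mh-\Delta(\beta h)$, which expands to
$$\Delta F(y)=\sum_z\Big(M(y,z)-1_{y\sim z}\big(\beta(y)+\beta(z)\big)\Big)\big(h(z)-h(y)\big)=:\sum_zY_0(y,z).$$
The kernel $Y_0$ is antisymmetric and does not depend on the choice of $h$.

The first factor in the sum is a Lipschitz function of $\alpha$. By Lemma 3.1, it vanishes when $\alpha$ is replaced by $\nabla a$ with $a$ affine on $B(y,K)$, because $\psi\circ\nabla a=\sum_s\psi(s)A_s$. Hence $|Y_0|\le C_\mu H$. That factor also vanishes when $\omega$ is parallel at $y$, so $Y_0(y,\cdot)=0$ for $y\notin S$.

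Finally, $u=g^2-|\alpha|^2+F$ is a Lipschitz function of $\mu_y(\alpha)$, and it equals $|\mu|^2$ wherever $g\le\delta_\mu$. So $Y=\nabla u-Y_0$ satisfies (4.2).

*Step 3: small average implies small supremum.* We claim that there is $\varepsilon_\mu>0$, depending only on $\mu,\delta,D$, such that for $1/\varepsilon_\mu\le r\le R/4$,
$$\operatorname{Av}_{B(x,r)}(g^2+r^2e)\le\varepsilon_\mu\quad\Longrightarrow\quad g\le\min(\delta,\delta_\mu)\ \text{ on }B(x,r/2).\tag{4.3}$$

Fix $y\in B(x,r/2)$. Put $B_i=B(y,2^i)$, $U_i=\operatorname{Av}_{B_i}g^2$ and $E_i=4^i\operatorname{Av}_{B_i}e$. Let $i_0$ be least with $2^{i_0}\ge K+3$, and let $J$ be greatest with $2^{J+7}\le r/2$.

Suppose $i_0\le i\le J$ and $U_{i+1}\le\delta_\mu^2/4$. Then the mean of $g$ on $B_{i+1}$ is at most $\delta_\mu/2$. By (2.1) and Chebyshev's inequality,
$$\operatorname{Av}_{B_i}1_S\le C\operatorname{Av}_{B_{i+1}}1_{\{g>\delta_\mu\}}\le C_\mu E_{i+7}^{\nu/2}.$$
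Also $4^i\operatorname{Av}_{B_i}H^2\le CE_{i+7}$. By Cauchy–Schwarz,
$$2^i\operatorname{Av}_{B_i}|Y|\le C_\mu E_{i+7}^{\nu'},\qquad \nu'=\tfrac12+\tfrac\nu4>1 .$$

Let $T_j=\max_{j\le i\le J+7}U_i+\sum_{i=j}^{J+7}E_i$. Doubling gives $T_J\le C\varepsilon_\mu$. If $i_0\le j<J$ and $T_{j+1}\le\delta_\mu^2/4$, then Lemma 2.2, applied to (4.2) at each of the indices $j,\dots,J-1$, gives
$$T_j\le C\varepsilon_\mu+C_\mu T_{j+1}^{\nu'} .$$
For small $\varepsilon_\mu$, downward induction yields $T_{i_0}\le2C\varepsilon_\mu$. Since $g(y)^2\le CU_{i_0}$, this proves (4.3).

*Step 4: choosing $\mu$ and $r$.* Cover the compact convex set of sorted vectors of norm at most $1$ by finitely many sets $\{\mu':|\mu'-\mu|^2<\varepsilon_\mu/4\}$. Let $\varepsilon$ be the least of these finitely many $\varepsilon_\mu$. Lemma 2.2 applied to $|\alpha|^2$ gives
$$\sum_{2^i\le R/8}4^i\operatorname{Av}_{B(x,2^i)}e\le C .$$
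By pigeonholing among the largest scales, there is $r\in[\theta'R,R/512]$, with $\theta'=\theta'(D,\delta)>0$, such that $r^2\operatorname{Av}_{B(x,64r)}e\le c\varepsilon$.

Let $\bar\mu$ be the mean of $\mu_y(\alpha)$ over $B(x,r)$. For small $c$, (4.1), the Poincaré inequality and doubling give
$$\operatorname{Av}_{B(x,r)}|\mu_y(\alpha)-\bar\mu|^2\le\varepsilon/8,\qquad r^2\operatorname{Av}_{B(x,r)}e\le\varepsilon/4 .$$
Choose $\mu$ from the finite family with $|\bar\mu-\mu|^2<\varepsilon_\mu/4$. Then (4.3) applies, and Step 1 gives the required form on $B(x,r/4)$. ∎

**Proof of Theorem 3.** By Lemma 2.1(b), $\nabla h$ is bounded. Apply Theorem 4.1 to a multiple of $\nabla h$, and let $R\to\infty$ and then $\delta\to0$. This shows that $|\nabla h|$ is constant, so $h$ is affine.

Let $a:V\to\mathbb R^l$ have as components an orthonormal basis of these functions modulo constants, normalised to vanish at some vertex. The labels of $\nabla a$ have constant multiplicities $w_s=w_{-s}$, so $a$ maps onto the group $\mathcal L$ that they generate. For every additive map $\lambda:\mathcal L\to\mathbb R$, the function $\lambda\circ a$ is harmonic with constant gradient norm. Hence $\mathcal L$ has rank at most $l$. It spans $\mathbb R^l$, so it is a lattice. ∎

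## 5. Charts in scaling limits

A *$k$-chart* on a ball is a map $a$ from the ball to $\mathbb R^k$ whose gradient agrees, on the edges inside the ball, with an orthonormal $k$-tuple of forms parallel on the ball. The *rank* of the ball is the largest such $k$. It is at most $N$.

Let $a$ be a chart of maximal dimension on $B(x,r)$. It is unique up to Euclidean isometry. If its labels generate a lattice $\mathcal L$, define the *density*
$$\rho(x,r)=\frac{\#\{y\in B(x,r/10):a(y)=a(x)\}}{\operatorname{covol}\mathcal L}.$$
In rank $0$ the covolume is $1$.

### Setting for §5 and §6

Let $(G_n,o_n)$ be rooted admissible graphs and let $R_n\to\infty$. Let $m_n$ be counting measure divided by $v(o_n,R_n)$. By doubling, a subsequence of $(V_n,d/R_n,m_n,o_n)$ converges in the pointed measured Gromov–Hausdorff sense. The limit $(X,d,m,o)$ is a proper geodesic space, and $m$ has full support. **We assume that $X$ is not a point.**

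To avoid further subsequences, all limits are taken along a fixed nonprincipal ultrafilter. Statements involving $n$ are meant for almost all $n$ in this sense. For $z\in X$ choose $z_n\to z$, and write
$$B_n(z,r)=B(z_n,rR_n),\qquad\nabla_n=R_n\nabla,\qquad\operatorname{div}_n=R_n\operatorname{div},\qquad\Delta_n=R_n^2\Delta .$$

We write $f_n\to f$ if $f_n(y_n)\to f(y)$ whenever $y_n\to y$. Then $f$ is continuous and the convergence is locally uniform. If $q_n$ is bounded in $L^2(m_n)$ and supported in $B_n(o,r)$ for a fixed $r$, then $q_nm_n$ converges weakly to $qm$ for some $q\in L^2(m)$ obeying the same bound. We call $q$ the *weak limit*.

A *test sequence* $f=(f_n)$ is supported in some $B_n(o,r)$ and has $f_n$ and $\Delta_nf_n$ uniformly bounded. By Lemma 2.1(b), $\nabla_nf_n$ is bounded, so $f_n$ converges to a Lipschitz function, also written $f$. We write $\Delta f$ for the weak limit of $\Delta_nf_n$. Test sequences form an algebra containing the cutoffs, so their limits are dense in $C_0(X)$.

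Let $p(z)\le N$ be the largest size of an orthonormal tuple $\omega_n$ of parallel forms on $B_n(z,r)$, over all fixed $r>0$. A sequence of tuples of this size is a *frame at $z$*. By maximality, parallel forms on a smaller ball $B_n(z,r')$ are linear combinations of the frame.

**Lemma 5.1.** *Given a frame $\omega_n$ at $z$ and a test sequence $f$, there is a unique $f'(z)\in\mathbb R^{p(z)}$ with*
$$\lim_{r\to0}\ \lim_n\ \sup_{B_n(z,r)}|\nabla_nf_n-f'(z)\cdot\omega_n|=0 .$$

*Proof.* For small $r$, let $h_n$ be harmonic on $B_n(z,r)$ and equal to $f_n$ outside. Lemma 2.1(c) gives $|f_n-h_n|\le C_fr^2$. Then Lemma 2.1(b) gives $|\nabla_n(f_n-h_n)|\le C_fr$ on $B_n(z,r/2)$.

Apply Theorem 4.1 to $\nabla_nh_n$. For each $\delta>0$ we obtain a ball $B_n(z,r')$ on which $\nabla_nf_n$ is within $\delta$ of some $\lambda_n\cdot\omega_n$. The vector $\lambda_n$ is within $\delta$ of $\big(\langle\nabla_nf_n,\omega_n^i\rangle(z_n)\big)_i$. Take $f'(z)$ to be the limit of the latter. ∎

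Thus $\langle\nabla_nf_n,\nabla_ng_n\rangle$ converges to the continuous function $f'\cdot g'$. Inner products of $\nabla_nf_n$ with unit parallel forms converge as well, since such a form extends to a frame. Also
$$f'(z)=0\iff f(y)-f(z)=o(d(y,z))\ \text{ as }y\to z.\tag{5.1}$$
The forward implication is immediate. Conversely, suppose $f'(z)\ne0$. Every nearby vertex has an outgoing edge on which $f'(z)\cdot\omega_n\ge c|f'(z)|$. For small $r$, following such edges for $\lfloor rR_n\rfloor$ steps increases $f$ by at least $c|f'(z)|r/2$.

Define
$$\kappa(z)=\dim\{f'(z):f\text{ a test sequence}\},\qquad k=\max_X\kappa,\qquad\mathcal R=\{\kappa=k\}.$$
The *regular set* $\mathcal R$ is open, by continuity of Gram matrices.

If $a_n$ is a $j$-chart on $B_n(z,r)$ with $a_n(z_n)=0$, then the components of $a_n/R_n$, multiplied by a cutoff, are test sequences. Hence
$$\operatorname{rank}B_n(z,r)\le\kappa(z)\le k .\tag{5.2}$$

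**Lemma 5.2.** *Let $\xi_n$ be an orthonormal $k$-tuple of parallel forms on $B_n(z,4r)$. Suppose test sequences $f^1,\dots,f^k$ satisfy $|\nabla_nf^i_n-\xi_n^i|\le\delta$ there, where $0\le\delta\le c$. If $\gamma_n$ starts in $B_n(z,r)$ and $|\gamma_n|\le2rR_n$, then the distance between its endpoints is at most*
$$C|\xi_n(\gamma_n)|+C\delta|\gamma_n|+o(R_n).$$

*Proof.* Let $y_0,y_1$ be the limits of the endpoints. A multiple of a cutoff gives a test sequence $f$ with $|\nabla_nf_n|\le C$ and $f(y_0)-f(y_1)=d(y_0,y_1)$.

At each $y\in B(z,3r)$ the vectors $(f^i)'(y)$ are almost orthonormal. Since $k$ is maximal, $f'(y)=\sum_i\lambda_i(f^i)'(y)$ with $|\lambda|\le C$. Fix $\varepsilon>0$. By Lemma 5.1, $|\nabla_nf_n-\lambda\cdot\xi_n|\le C\delta+\varepsilon$ on some ball $B_n(y,r_y)$.

Shuffle $\gamma_n$ by Lemma 3.2. By compactness, the result can be cut into a number of pieces bounded independently of $n$, each lying in one of these balls. Along a piece $\sigma$, the function $R_nf_n$ changes by at most
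$$C\frac{|\sigma|}{|\gamma_n|}|\xi_n(\gamma_n)|+C+C(\delta+\varepsilon)|\sigma| .$$
Sum over the pieces and let $\varepsilon\to0$. ∎

A parallel form can have nonzero sums around long closed walks. The next lemma shows that, at a regular point, enough parallel forms are gradients.

**Lemma 5.3.** *If $z\in\mathcal R$, then $B_n(z,r)$ has rank $k$ for some fixed $r>0$.*

*Proof.* Let $p=p(z)$. Choose a frame $\omega_n$ at $z$ and test sequences such that $(f^1)'(z),\dots,(f^k)'(z)$ are the first $k$ coordinate vectors of $\mathbb R^p$. A *loop* will mean a closed walk based at $z_n$.

For small $r$, let $\Lambda_r$ be the set of limits of $\omega_n(\gamma_n)/|\gamma_n|$, over loops with $0<|\gamma_n|\le rR_n$. These compact subsets of the unit ball decrease to a set $\Lambda_0$ as $r\downarrow0$. Gradients sum to zero around loops, so by Lemma 5.1 the first $k$ coordinates vanish on $\Lambda_0$.

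Choose a basis $u_1,\dots,u_l\in\Lambda_0$ of the span of $\Lambda_0$. Then $l\le p-k$. Choose $M$ so that every element of $\Lambda_0$ is $\sum c_iu_i$ with $1+\sum|c_i|\le M$. Now choose, in this order:

* $\delta$, a sufficiently small multiple of $1/M$;
* $\theta=\theta(D,\delta)$ from Theorem 4.1;
* $\varepsilon$, a sufficiently small multiple of $\theta$;
* $r$ so small that $\Lambda_r$ lies within $\varepsilon$ of $\Lambda_0$, the frame is parallel on $B_n(z,4Mr)$, and $|\nabla_nf_n^i-\omega_n^i|\le\varepsilon/M$ there for $i\le k$.

Put $T=rR_n$. Represent each $u_i$ by loops $\gamma_n^i$ of length at most $\varepsilon T$, and let $W_n$ be the span of the vectors $\omega_n(\gamma_n^i)$.

*Claim: $\omega_n(\gamma)\in W_n$ for every loop of length at most $T$.*

Granting this, each form $\lambda\cdot\omega_n$ with $\lambda\perp W_n$ has a primitive on $B(z_n,T/3)$, obtained by summing along geodesics from $z_n$. Since $\dim W_n^\perp\ge k$, the lemma follows from (5.2).

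Suppose the claim fails. Choose $\lambda_n\perp W_n$ such that $\alpha=\lambda_n\cdot\omega_n$ has maximal sum exactly $T$ over loops of length at most $T$. Let $\gamma_n$ attain the maximum.

*A bounded harmonic representative of $\alpha$.* Every closed walk $\gamma$ in $B=B(z_n,T/4)$ satisfies $|\alpha(\gamma)|\le3|\gamma|$. To see this, repeat $\gamma$ many times and cut it into pieces of length $\lfloor T/2\rfloor$, with one remainder. Joining the cut points to $z_n$ by geodesics produces loops of length at most $T$, each contributing at most $T$.

Hence $\phi(y)=\inf_\gamma(3|\gamma|+\alpha(\gamma))$, taken over walks in $B$ from $z_n$ to $y$, is finite. The form $\alpha-\nabla\phi$ is bounded by $3$ on each edge of $B$.

Among the forms on the edges of $B$ that differ from $\alpha$ by a gradient, let $\beta$ have the least $\ell^2$ norm. It is harmonic on $B(z_n,T/5)$, and the mean of $|\beta|^2$ there is at most $C$. Lemma 2.2, with $u=|\beta|^2$ and $j=0$, gives $|\beta|\le C$ on $B(z_n,T/10)$. By Theorem 4.1,
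$$|\beta-\lambda_n'\cdot\omega_n|\le C\delta\ \text{ on }B(z_n,\theta T/10),\qquad|\lambda_n'|\le C .\tag{5.3}$$

*Shrinking the extremal loop.* The limit of $\omega_n(\gamma_n)/|\gamma_n|$ is within $\varepsilon$ of some $\sum c_iu_i\in\Lambda_0$. For each $i$, append to $\gamma_n$ exactly $\lfloor|c_i||\gamma_n|/|\gamma_n^i|\rfloor$ copies of $\gamma_n^i$, reversed if $c_i>0$. Then shuffle. Since $\lambda_n\perp W_n$, the resulting loop $\gamma'$ satisfies
$$|\gamma'|\le MT,\qquad\alpha(\gamma')=T,\qquad|\omega_n(\sigma)|\le C\varepsilon T\ \text{ for all subwalks }\sigma .$$
Apply Lemma 5.2, with radius $Mr$, to its initial segments. It shows that $\gamma'$ stays within $C\varepsilon T+o(R_n)$ of $z_n$, and so lies in $B(z_n,\theta T/10)$. By (5.3),
$$T=\alpha(\gamma')=\beta(\gamma')\le C\varepsilon T+C\delta MT<T .$$
This contradiction proves the claim. ∎

**Lemma 5.4.** *Suppose $B_n(z,r)$ has rank $k$. Then $\rho_n=\rho(z_n,rR_n)$ is defined, and*
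$$v(z_n,rR_n)\asymp\rho_n\,(rR_n)^k .$$
*Up to equality for almost all $n$, the sequence $(\rho_n)$ does not depend on $r$ or on the choice of $z_n\to z$. It is a locally constant function of $z\in\mathcal R$.*

*Proof.* Let $a_n$ be a $k$-chart with $a_n(z_n)=0$, and let $\mathcal L$ be the group generated by its labels. For each additive $\lambda:\mathcal L\to\mathbb R$, the function $\lambda\circ a_n$ is harmonic with constant gradient norm in the interior of the ball. So its gradient is parallel on $B_n(z,r/2)$. By (5.2), $\mathcal L$ has rank at most $k$. The labels span $\mathbb R^k$ and have norm at most $1$, so $\mathcal L$ is a lattice with covering radius at most $N$.

Lemma 5.2 with $\delta=0$, applied to geodesics, gives uniformly for $x,y\in B_n(z,r/10)$
$$|a_n(x)-a_n(y)|\le d(x,y)\le C|a_n(x)-a_n(y)|+o(R_n).\tag{5.4}$$

For $\zeta\in\mathcal L$ let $F(\zeta)=\{x\in B_n(z,r/10):a_n(x)=\zeta\}$. If $|\zeta|\le2crR_n$ with $c$ small, then $F(\zeta)\subset B_n(z,r/20)$. When $\zeta$ and $\zeta+s$ are both in this range, counting the edges with label $s$ between their fibres gives
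$$w_s|F(\zeta)|=w_{-s}|F(\zeta+s)| .$$
So these fibres have equal size. Every $\zeta\in\mathcal L$ is a sum of labels. Ordered as in Lemma 3.2, the partial sums stay within $C$ of the segment $[0,\zeta]$. Therefore $|F(\zeta)|=|F(0)|$ whenever $|\zeta|\le crR_n$.

The number of such lattice points is $\asymp(rR_n)^k/\operatorname{covol}\mathcal L$, because the covering radius is bounded. The union of their fibres lies between $B_n(z,cr)$ and $B_n(z,r)$. Doubling now gives the volume estimate.

Finally, let $y_n\to y\in B(z,cr/2)$, and let $a_n'$ be a $k$-chart on $B(y_n,r'R_n)$ for some fixed $r'>0$. By (5.2), on a small ball $B_n(y,r'')$ the two charts differ by a Euclidean isometry. So their lattices have the same covolume. By (5.4) for each chart, their fibres through $y_n$ have diameter $o(R_n)$, and hence coincide. Thus $\rho(y_n,r'R_n)=\rho_n$. ∎

## 6. The regular set is connected

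Let $U$ be a connected component of $\mathcal R$. It is open, since $X$ is geodesic. We will show that $U$ has full measure. The first step shows that there is no flux out of $U$ in a parallel direction.

**Lemma 6.1.** *Let $\omega_n$ be a unit parallel form on $B_n(z,10r)$. Let $u_n\to u$ be supported in $B_n(z,r)$. Suppose $\langle\omega_n,\nabla_nu_n\rangle$ is bounded in $L^2(m_n)$, with weak limit $q$. Then $\int_Uq\,dm=0$.*

*Proof.* Put $Q_\pm=I+(\Delta\pm\omega_n)/D$. On $B_n(z,10r)$ these matrices are stochastic and are transposes of each other. By Lemma 3.1 they commute there with each other and with $\Delta$. For $|t|\le r$ write $Q^{(t)}=Q_{\operatorname{sgn}t}^{\lfloor|t|R_n\rfloor}$.

*The limit is a deterministic motion.* Let $f$ be a test sequence and $j\le rR_n$. The functions $Q_\pm^jf_n$ and $\Delta_nQ^j_\pm f_n=Q^j_\pm\Delta_nf_n$ are uniformly bounded on $B_n(z,8r)$. By Lemma 2.1(b), $\nabla_nQ_\pm^jf_n$ is bounded on $B_n(z,7r)$.

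Run the $Q_\pm$-chain $(x_i)$ from $y_n\to y$, where $d(y,z)<6r$. The martingale $Q_\pm^{j-i}f_n(x_i)$ has increments $O(1/R_n)$. So the variance of $f_n(x_j)$ is $O(1/R_n)$. Test sequences separate points, so the law $Q^{(t)}(y_n,\cdot)$ converges to a point mass at some $\Phi_t(y)$. By the gradient bound this point does not depend on $y_n$, and
$$Q^{(t)}f_n\to f\circ\Phi_t .$$
In particular, $f\circ\Phi_t$ is locally the limit of a test sequence.

*Properties of $\Phi_t$.* The chain moves at most one edge per step, so $d(\Phi_ty,\Phi_sy)\le|t-s|$. Let $f_n$ be a cutoff for $B_n(\Phi_ty,\ell)$ with $\ell$ small, and apply Lemma 2.1(b) to $Q^{(t)}f_n$ at radius $\ell R_n$. This gives $\Phi_t(B(y,c\ell))\subset B(\Phi_ty,\ell)$, so $\Phi_t$ is locally Lipschitz.

The functions $R_n\omega_nf_n=2\langle\omega_n,\nabla_nf_n\rangle$ converge to a continuous function, so their increments across edges tend to zero locally uniformly. Hence
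$$(Q_+Q_--I)f_n=\big(2\Delta/D+(\Delta^2-\omega_n^2)/D^2\big)f_n=o(1/R_n).$$
Telescoping gives $\Phi_{-t}\Phi_t=\mathrm{id}$ on $B(z,4r)$. So near each point of $B(z,3r)$, $\Phi_t$ is a bi-Lipschitz homeomorphism between open sets. It preserves $m$ there, because the columns of $Q_\pm$ sum to $1$.

By (5.1), composition with $\Phi_t$ preserves linear independence of derivatives. Using this for $t$ and $-t$ gives $\kappa(\Phi_ty)=\kappa(y)$ for $y\in B(z,r)$. The path $t\mapsto\Phi_ty$ therefore lies in one component of $\mathcal R$ or avoids $\mathcal R$. Thus $1_U\circ\Phi_t=1_U$ on $B(z,r)$.

*Conclusion.* For a test sequence $f$,
$$\int u_n(Q_-^jf_n-f_n)\,dm_n=\frac1D\sum_{i<j}\int\big(\Delta u_n+2\langle\omega_n,\nabla u_n\rangle\big)\,Q_-^if_n\,dm_n .$$
After summation by parts, the terms containing $\Delta u_n$ contribute $O(j/R_n^2)$ in total. Take $j=\lfloor rR_n\rfloor$. Since $Q_-^{i+1}f_n-Q_-^if_n=O(1/R_n)$ uniformly, the remaining Riemann sums converge, and
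$$\int u\,(f\circ\Phi_{-r}-f)\,dm=\frac2D\int_0^r\!\!\int q\;f\circ\Phi_{-s}\,dm\,ds .$$
By $L^2$ approximation and invariance of $m$, this holds for $f=1_U$. It then reads $0=(2r/D)\int_Uq\,dm$. ∎

**Proposition 6.2.** *The set $\mathcal R$ is connected and dense in $X$.*

*Proof.* Let $\tilde U$ be the largest open set with $m(\tilde U\setminus U)=0$. It suffices to show that $\partial\tilde U=\emptyset$. Then $\tilde U=X$, so $U$ is dense and is the only component of $\mathcal R$.

Suppose otherwise, and choose $z\in\partial\tilde U$ with $p(z)$ maximal. Let $\omega_n$ be a frame at $z$, parallel on $B_n(z,10r)$. By maximality, it is also a frame at every point of $\partial\tilde U\cap B(z,r)$.

*Step 1. For every test sequence $f$ supported in $B_n(z,r/2)$,*
$$\int_U\Delta f\,dm=0.\tag{6.1}$$

Put
$$u_n^i=\langle\nabla_nf_n,\omega_n^i\rangle,\qquad\sigma_n=\Big(|\nabla_nf_n|^2-\sum_i(u_n^i)^2\Big)^{1/2}.$$
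By Lemma 5.1 these converge to continuous functions, and the limit $\sigma$ vanishes on $\partial\tilde U$.

At each vertex these quantities are $1$-Lipschitz functions of $\nabla_nf_n$, since $\sigma_n$ is its distance to the span of the frame. If $f_n$ is replaced by a function affine on $B(x,K)$, they take the same values at $x$ and at its neighbours, by Lemma 3.1(1) and polarisation. The last part of that lemma therefore gives
$$|\nabla_nu_n^i|+|\nabla_n\sigma_n|\le CR_n^2H_{f_n}.$$
The right side is bounded in $L^2(m_n)$, because $\sum\Gamma_2(f_n)=\sum(\Delta f_n)^2$.

Define the form
$$\eta_n(x,y)=\nabla_nf_n(x,y)-\tfrac12\sum_i\big(u_n^i(x)+u_n^i(y)\big)\omega_n^i(x,y).$$
It satisfies
$$|\eta_n(x,y)|\le C(\sigma_n(x)+\sigma_n(y)),\qquad\operatorname{div}_n\eta_n=\Delta_nf_n-\sum_i\langle\omega_n^i,\nabla_nu_n^i\rangle .$$
Let $q$ be the weak limit of $\operatorname{div}_n\eta_n$. By Lemma 6.1, it suffices to prove $\int_Uq\,dm=0$.

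Let $\psi_\varepsilon$ be $0$ on $[0,\varepsilon]$, $1$ on $[2\varepsilon,\infty)$, and linear in between. Put
$$\eta_n^\varepsilon(x,y)=\psi_\varepsilon\big(\min(\sigma_n(x),\sigma_n(y))\big)\,\eta_n(x,y).$$
Write $t=|\sigma_n(x)-\sigma_n(y)|$. The factor in front of $\eta_n$ differs from $\psi_\varepsilon(\sigma_n(x))$ by at most $\min(1,t/\varepsilon)$. When it differs at all, $|\eta_n(x,y)|\le C(\varepsilon+t)$. The product of these two bounds is at most $Ct$, so
$$|\operatorname{div}_n\eta_n^\varepsilon|\le|\operatorname{div}_n\eta_n|+C|\nabla_n\sigma_n| .$$
Hence the weak limits $q_\varepsilon$ of $\operatorname{div}_n\eta_n^\varepsilon$ are bounded in $L^2(m)$, uniformly in $\varepsilon$. Also $|\eta_n^\varepsilon-\eta_n|\le C\varepsilon+o(1)$. Summing by parts against test sequences shows that $q_\varepsilon\to q$ weakly in $L^2(m)$ as $\varepsilon\to0$.

The supports of $\eta_n^\varepsilon$ accumulate only on the compact set $\{\sigma\ge\varepsilon\}$. This set misses $\partial\tilde U$, so its parts inside and outside $\tilde U$ are a positive distance apart. By antisymmetry, $\operatorname{div}\eta_n^\varepsilon$ sums to zero near each part. So $\int_{\tilde U}q_\varepsilon\,dm=0$, and letting $\varepsilon\to0$ proves (6.1).

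*Step 2: a contradiction.* Let $\varepsilon\ll r$. The open $\varepsilon$-ball about $z$ meets $\tilde U$. It also meets $X\setminus U$ in positive measure, since $z\notin\tilde U$. So there is a difference $\phi$ of two continuous probability densities supported in that ball with $\int_U\phi\,dm\ge1/2$.

Choose $\phi_n\to\phi$ supported in $B_n(z,\varepsilon)$, with $\int\phi_n\,dm_n=0$ and $\int|\phi_n|\,dm_n\le2$. Put
$$g_n=\int_0^{r^2}P_{tR_n^2}\phi_n\,dt,\qquad\text{so that}\qquad\Delta_ng_n=P_{r^2R_n^2}\phi_n-\phi_n .$$
In what follows, implied constants may depend on $z$ and $r$ but not on $\varepsilon$.

Since $\phi_n$ has mean zero, the gradient bound in (2.2) gives $P_{r^2R_n^2}\phi_n=O(\varepsilon)$ on $B_n(z,r)$, and $g_n=O(\varepsilon)$ on $B_n(z,r)\setminus B_n(z,r/8)$. Let $\chi_n$ be a cutoff for $B_n(z,r/2)$. By Lemma 2.1(b), $\nabla_ng_n=O(\varepsilon)$ wherever $\nabla\chi_n\ne0$. Thus $(\chi_ng_n)$ is a test sequence with
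$$\Delta_n(\chi_ng_n)=-\phi_n+O(\varepsilon).$$
Now (6.1) gives $1/2\le O(\varepsilon)$, which is false for small $\varepsilon$. ∎

## 7. Proof of Theorem 1

Fix an admissible graph. Form an auxiliary graph $\mathcal B$ whose vertices are the pairs $b=(x,j)$ with $x\in V$ and $j\in\{0,1,2,\dots\}$. The pair represents the ball $B(x,2^j)$, and $j$ is its *level*. Join distinct pairs $(x,j)$ and $(y,j')$ if $|j-j'|\le1$ and $d(x,y)\le2^{\min(j,j')}$.

Each level is connected. By doubling, $\varphi(b)=\log_2v(x,2^j)$ is $C$-Lipschitz on $\mathcal B$.

Let $Z_k$ consist of level $0$ together with all balls of rank at least $k$. Let $h_k$ be the distance to $Z_k$ in $\mathcal B$. Then $h_0=0$ and $h_{N+1}(x,j)=j$.

**Proposition 7.1.** *For $0\le k\le N$ and each integer $M\ge0$ there is an integer $F=F_k(M)>M+1$, depending only on $k,M,D$, with the following property. Suppose $b=(x,j)$ has $h_k(b)\le M$ and $h_{k+1}(b)\ge F$. Then:*

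1. *all $b'=(x',j')\in Z_k$ within distance $M+1$ of $b$ have the same well-defined density $\rho$, and $|\varphi(b')-kj'-\log_2\rho|\le C$, with $C$ independent of $M$;*
2. *$(y,j-F)\in Z_k$ for some $y\in B(x,2^j)$.*

*Proof.* Take $C$ from Lemma 5.4. Suppose that for every large $n$ there is a counterexample $b_n=(o_n,j_n)$ with $F=n$, in some admissible graph $G_n$. Then $j_n\ge n$. Form a limit $X$ with $R_n=2^{j_n}$.

If $X$ is a point, then $\operatorname{diam}G_n=o(R_n)$. All balls within distance $M+1$ of $b_n$ are then the whole finite graph, with rank $0$ and density $|V_n|$. So $k=0$ and both assertions hold, a contradiction.

Otherwise, for fixed $z$ and $i$, the ball $B_n(z,2^{-i})$ is at bounded distance from $b_n$ in $\mathcal B$. So it has rank at most $k$. On the other hand, some ball within distance $M$ of $b_n$ has rank at least $k$. By (5.2) and Lemma 5.3, $\max\kappa=k$.

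By Lemma 5.4 and the connectedness of $\mathcal R$, any two sequences of balls as in (1) have equal densities and satisfy the volume estimate, for almost all $n$. So (1) holds for almost all $n$. Since $\mathcal R$ is dense, it meets $B(o,1/2)$. Restricting a chart from Lemma 5.3 then gives (2) for almost all $n$. This is a contradiction. ∎

Consider a connected subset of $\mathcal B$ on which $h_k\le M$ and $h_{k+1}\ge F_k(M)$. For two adjacent vertices of it, their nearest points in $Z_k$ lie within $M+1$ of both. So a single density $\rho$ serves for the whole subset, and on it
$$|\varphi(x,j)-kj-\log_2\rho|\le C\big(1+h_k(x,j)\big),\tag{7.1}$$
with $C$ independent of $M$.

Call a path in $\mathcal B$ *rising* if its level never decreases. Part (b) of the next lemma says that a dimension, once lost, does not return.

**Lemma 7.2.** *There are positive integers $t_k$, $t_k'$ and constants $C_k$, depending only on $D$, with the following property for $0\le k\le N$. Let $b_0,\dots,b_l$ be a rising path, with levels $j_0,\dots,j_l$, on which $h_{k+1}\ge t_k$. Then:*

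*(a) $\varphi(b_l)-\varphi(b_0)\le k(j_l-j_0)+C_k$;*

*(b) if $k\ge1$ and $h_k(b_0)\ge t_k'$, then $h_k>t_{k-1}$ on the whole path.*

*Moreover, $t_0=F_0(0)$ and $t_k\ge F_k(t_k')$ for $k\ge1$.*

*Proof.* For $k=0$, (a) follows from (7.1). Let $k\ge1$ and argue by induction. Put $t=t_{k-1}$. With $C$ from (7.1), choose
$$t_k'>t+1+2C(1+t)+C_{k-1},\qquad M=F_k(t_k'),\qquad t_k=F_k(M)+M+1 .$$

Suppose (b) fails. Passing to a subpath, we may assume that $h_k(b_0)=t_k'$, that $h_k(b_l)=t$, and that $t\le h_k\le t_k'$ throughout.

By Proposition 7.1(2), there is $(y,j_0-M)\in Z_k$ such that $(y,j_0)$ is equal or adjacent to $b_0$. On the vertical path from $(y,j_0-M)$ to $(y,j_0)$ we have $h_k\le M$ and $h_{k+1}\ge F_k(M)$. Along it, $h_k$ goes from $0$ to at least $t_k'-1$. Let $b_*=(y,j_*)$ be its last vertex with $h_k=t$. Then
$$j_l-j_*\ge j_0-j_*\ge t_k'-1-t .$$

We now have a rising path from $b_*$ through $b_0$ to $b_l$ on which $t\le h_k\le M$ and $h_{k+1}\ge F_k(M)$. At both ends $h_k=t$. So (7.1), together with (a) for $k-1$, gives
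$$k(j_l-j_*)-2C(1+t)\le\varphi(b_l)-\varphi(b_*)\le(k-1)(j_l-j_*)+C_{k-1}.$$
This contradicts the choice of $t_k'$ and proves (b).

For (a), split the path at its first vertex with $h_k\ge t_k'$, if there is one. Before that vertex use (7.1). From that vertex on, (b) allows us to use (a) for $k-1$. ∎

**End of the proof of Theorem 1.** Put $J_{N+1}=t_N$ and $J_0=\infty$. For $k=N,\dots,1$, let $J_k$ be the least level $j\ge J_{k+1}$ that contains a vertex with $h_k\ge t_k'$. If there is none, put $J_k=\infty$.

We claim that $h_{k+1}\ge t_k$ on all levels $j\ge J_{k+1}$. For $k=N$ this holds because $h_{N+1}=j$. Suppose it holds for some $k\ge1$, and that $J_k<\infty$. Levels are connected, so every vertex of level at least $J_k$ is reached by a rising path from the vertex defining $J_k$. Lemma 7.2(b) then gives the claim for $k-1$. If $J_k=\infty$, the claim for $k-1$ is vacuous.

Each nonempty slab $J_{k+1}\le j<J_k$ is connected. On it, $h_{k+1}\ge t_k$, and $h_k<t_k'$ (or $h_0=0$ when $k=0$). By (7.1), the function $\varphi(x,j)-kj$ has oscillation at most $C$ on the slab. The same is therefore true of
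$$\varphi(x,j)-\sum_{i=1}^N\min(j,J_i).$$
This function is $C$-Lipschitz on $\mathcal B$ and is bounded by $C$ on the levels $j\le t_N$. There are at most $N+1$ slabs, so it is bounded by $C$ everywhere.

Put $L_i=2^{J_i}$. This proves the theorem for $r=2^j$, and doubling gives it for all $r\ge1$. ∎
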